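\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cp}{\operatorname{cap}}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\providecommand{\set}[1]{\{#1\}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\vec}[1]{\boldsymbol{#1}}
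\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}
\title[A Wiener criterion for the Neumann problem]
{A Wiener criterion and scale invariant estimates for the Neumann problem in domains with the cone condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35J25, 31B25; Secondary 35J08, 35B45, 35B65}
\keywords{Neumann boundary condition, Wiener criterion, Regular boundary point, Cone condition, Green function}

\begin{abstract}
We find a necessary and sufficient condition for continuity at a boundary point of all solutions to the Neumann problem for $Lu=-\dv(\mathbf A\nabla u+\vec bu)+\vec c\cdot\nabla u+du$, in an arbitrary bounded domain in $\bR^n$, $n\ge3$, with the interior cone condition.
A point is regular if and only if the domain cannot be disconnected there by a set that is thin in the sense of Wiener.
The matrix $\mathbf A$ is only bounded and elliptic, and the lower order coefficients and the data lie in scale invariant Lorentz spaces.
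In particular, all these operators have the same regular points as the Laplacian, which is the Neumann counterpart of the theorem of Littman, Stampacchia and Weinberger.
We also characterize the points where the scale invariant H\"older estimate holds, describe the solutions at irregular points, and give two-sided bounds for the Neumann Green function.
The cone condition cannot be relaxed to the John condition: in a John domain, the regular points may depend on the operator.
\end{abstract}
\maketitle

%------------------------------------------------------------------------------%
\section{Introduction}
%------------------------------------------------------------------------------%

We study the boundary continuity of solutions to the Neumann problem for the operator
\[
Lu=-\dv(\mathbf A\nabla u+\vec bu)+\vec c\cdot\nabla u+du
\]
in a bounded domain $\Omega\subset\bR^n$, $n\ge3$.
The coefficients are real and measurable, and
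\begin{equation}\label{coeff}
\mathbf A\xi\cdot\xi\ge\lambda\abs{\xi}^2,\quad \norm{\mathbf A}_{\infty}\le\Lambda,\qquad \vec b,\vec c\in L^{n,1}(\Omega),\quad d\in L^{n/2,1}(\Omega),
\end{equation}
where $\lambda>0$.
No symmetry, smallness or sign condition is imposed.
The domain is a finite union
\begin{equation}\label{union}
\Omega=\Omega_1\cup\dots\cup\Omega_N
\end{equation}
of bounded uniform domains, which we call the pieces, and nothing is assumed about the way they overlap.
Every bounded domain with the interior cone condition is of this form, since it is a finite union of Lipschitz domains \cite[\S\S1.1.8--1.1.9]{Maz11}.
Such a domain may contain cracks perforated by arbitrary holes.
It supports the Sobolev inequality, but in general not the Poincar\'e inequality on balls, and solutions are bounded but may be discontinuous at the boundary.

Our main purpose is to identify the regular points, that is, the points $x_0\in\partial\Omega$ at which every solution of the Neumann problem has a limit.
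Recall that a set $E$ is thin at $x_0$ if
\begin{equation}\label{thin}
\int_0^1\frac{\cp(E\cap B_r(x_0))}{r^{n-2}}\,\frac{dr}{r}<\infty,
\end{equation}
where $\cp$ is the Newtonian capacity.
For the Dirichlet problem, Wiener \cite{Wie24} showed that $x_0$ is regular exactly when $\bR^n\setminus\Omega$ is not thin at $x_0$, and Littman, Stampacchia and Weinberger \cite{LSW63} showed that the answer does not depend on $\mathbf A$.
We prove in Theorem~\ref{Wiener} that $x_0$ is regular for the Neumann problem if and only if
\begin{equation}\label{criterion}
\begin{gathered}
\text{no relatively closed set that is thin at $x_0$ splits $\Omega$, near $x_0$,}\\
\text{into two open parts neither of which is thin at $x_0$.}
\end{gathered}
\end{equation}
This condition can be checked on any decomposition \eqref{union}.
Take as vertices the pieces whose closures contain $x_0$, and join $\Omega_i$ to $\Omega_j$ when the integral \eqref{thin} diverges for $E=\Omega_i\cap\Omega_j$.
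Then \eqref{criterion} says that this graph is connected.
In general, a solution has one limiting value on each component of the graph, and these values are arbitrary (Theorem~\ref{Limits}).

Our second purpose is to obtain estimates whose constants do not depend on the overlaps.
The central one is a weak Harnack inequality, up to the boundary, on each piece (Theorem~\ref{Harnack}).
We also obtain a modulus of continuity in terms of Wiener integrals (Theorem~\ref{Oscillation}), and a capacity density condition that is equivalent to the scale invariant H\"older estimate (Corollary~\ref{Holder}).
For nearby points of the same piece, the Neumann Green function is comparable to $\abs{x-y}^{2-n}$ (Theorem~\ref{Green}).

We emphasize that straight cones cannot be replaced by twisted ones.
In the Appendix we construct a John domain with a point that is irregular for the Laplacian and regular for another uniformly elliptic operator.
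Thus no criterion independent of the coefficients exists for John domains.

Heuristically, a solution is nearly constant on each piece at each scale, and two pieces exchange their values at a rate given by the relative capacity of their overlap.
With three or more pieces, the different exchanges may take place on unrelated ranges of scales, so that there is no single scale at which the oscillation must decrease.
What is needed is that a lower bound for a supersolution on one piece survives through arbitrarily many scales.
We prove this by showing that a piece cannot lose a fixed part of its lower bound without passing a comparable bound to a new piece, and this can happen at most $N-1$ times.

To the best of our knowledge, no Wiener criterion for the Neumann problem was available in this generality, even for the Laplacian.
The study of this problem in irregular domains goes back to Maz'ya \cite{Maz68}.
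Boundary continuity is known in Lipschitz domains \cite{BH91,Nit11} and in uniform domains \cite{GS11,DDEMM,MP25}, where the Poincar\'e inequality holds on balls and all points are regular.
The Wiener test of \cite{KMN82} concerns the mixed problem, and measures the set that carries the Dirichlet condition.
Our starting point is the work of Kim and Sakellaris \cite{KS23}, who proved scale invariant bounds for solutions and for the Neumann Green function in Lipschitz domains, and we use their classes of data.
They allow $\vec b,\vec c\in L^n$ and $d\in L^{n/2}$ under a sign condition; we do not treat these larger spaces (see \cite{Sak21} for the role of $L^{n,1}$).
The results closest in spirit to \eqref{criterion} are those of \cite{MS97,JMS00}, where minimal Martin and Kuramochi points of finitely sheeted Riemann surfaces are counted by means of fine neighborhoods.
There the equation is the same on all sheets, and our pieces have no such symmetry.
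The graph above is an analogue of the infinite flow graph for consensus systems \cite{TN11,HT13}, and the example in the Appendix is inspired by the instability of the Liouville property \cite{Lyo87,Ben91}.

%------------------------------------------------------------------------------%
\section{Preliminaries}\label{sec2}
%------------------------------------------------------------------------------%
\subsection{Definitions}

A center $x_0\in\bR^n$ will always be understood, and we write $B_r=B_r(x_0)$ and $U(r)=U\cap B_r$ for any set $U$.
Suprema, infima and oscillations are essential ones, and $2^*=\frac{2n}{n-2}$.
Our test functions belong to
\[
V(R)=\set{\phi\in W^{1,2}(\Omega):\phi=0\text{ a.e. in }\Omega\setminus B_R}.
\]
They need not vanish on $\partial\Omega$, and they may have different traces on the two sides of a crack.
The data are $f\in L^{n/2,1}(\Omega)$, $\vec F\in L^{n,1}(\Omega)$ and, for those pieces that are Lipschitz domains, $g_i\in L^{n-1,1}(\partial\Omega_i)$.
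We say that $u\in W^{1,2}(\Omega(R))$ solves the Neumann problem for $L$ in $\Omega(R)$ if, for all $\phi\in V(R)$,
\begin{equation}\label{weak}
\int_\Omega(\mathbf A\nabla u+\vec bu)\cdot\nabla\phi+(\vec c\cdot\nabla u+du)\phi=\cF(\phi):=\int_\Omega f\phi+\vec F\cdot\nabla\phi+\sum_i\int_{\partial\Omega_i}g_i\phi,
\end{equation}
where the trace on $\partial\Omega_i$ is taken from $\Omega_i$.

\begin{definition}
A point $x_0\in\partial\Omega$ is regular for $L$ if $\osc_{\Omega(r)}u\to0$ as $r\to0$, whenever $u$ satisfies \eqref{weak} for some $R>0$ and some data as above.
\end{definition}

For a measurable set $D$ we put
\[
\cp_0D=\inf\Bigl\{\int_{\bR^n}\abs{\nabla\phi}^2:\ \phi\in L^{2^*}(\bR^n),\ \nabla\phi\in L^2(\bR^n),\ \phi\ge1\text{ a.e. in }D\Bigr\}.
\]
This quantity is monotone and subadditive, and $\abs{D}^{1-2/n}\le C\cp_0D$.
The Newtonian capacity $\cp E$ is the infimum of $\cp_0O$ over open sets $O\supset E$, so the two agree on open sets.
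If $E$ is thin at $x_0$, then $\cp E(r)=o(r^{n-2})$.
For bounded measurable $D$ we write
\[
\cW(D,r)=\int_r^\infty\frac{\cp_0D(\rho)}{\rho^{n-2}}\,\frac{d\rho}{\rho}.
\]

\subsection{Sobolev-Poincar\'e inequalities}

A bounded domain $U$ is uniform, with constant $M$, if any $x,y\in U$ are joined by a curve of length at most $M\abs{x-y}$ such that, for each point $z$ of the curve, one of the two subarcs determined by $z$ has length at most $M\dist(z,\partial U)$.
Bounded Lipschitz domains are uniform.
Let $M$ be a common constant for the pieces, and let $r_0=\frac18\min_i\diam\Omega_i$.

There is $K=K(n,M)\ge2$ such that, if $\Omega_i$ meets $B_{r/2}$ and $r\le2\diam\Omega_i$, then
\begin{equation}\label{PI}
\abs{\Omega_i(r)}\ge\frac{r^n}{K},\qquad \int_{\Omega_i(r)}\Bigl|\phi-\fint_{\Omega_i(r)}\phi\Bigr|^2\le Kr^2\int_{\Omega_i(Kr)}\abs{\nabla\phi}^2;
\end{equation}
see \cite{BS07,GS11}.
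If $\phi\in W^{1,2}(\Omega_i)$ vanishes outside a ball of radius $r_0$, then \eqref{PI} gives $\norm{\phi}_2\le C\diam\Omega_i\,\norm{\nabla\phi}_2$.
So, by the theorem of Jones \cite{Jon81}, $\phi$ has an extension $\tilde\phi\in W^{1,2}(\bR^n)$ with
\begin{equation}\label{ext}
\norm{\nabla\tilde\phi}_{L^2(\bR^n)}\le C\norm{\nabla\phi}_{L^2(\Omega_i)}.
\end{equation}
Summing over the pieces, we obtain
\begin{equation}\label{Sob}
\norm{\phi}_{L^{2^*}(\Omega)}\le C\norm{\nabla\phi}_{L^2(\Omega)},\qquad\phi\in V(r_0).
\end{equation}
Unless we say otherwise, $C$ and $c$ denote positive \emph{structural} constants, which depend only on $n$, $\lambda$, $\Lambda$, $M$ and $N$.

\begin{lemma}\label{CapLemma}
Suppose that $\Omega_i$ meets $B_{r/2}$ and $2r\le r_0$.
If $\psi\in W^{1,2}(\Omega_i(2Kr))$ vanishes on at least half of $\Omega_i(r)$, then
\[
\cp_0\bigl(\set{\psi\ge1}\cap\Omega_i(r)\bigr)\le C\int_{\Omega_i(2Kr)}\abs{\nabla\psi}^2.
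\]
\end{lemma}
\begin{proof}
By \eqref{PI}, the right side dominates $r^{-2}\int_{\Omega_i(2r)}\psi^2$.
Apply \eqref{ext} to $\zeta\psi$, where $\zeta$ is a standard cutoff that equals $1$ in $B_r$ and is supported in $B_{2r}$.
\end{proof}

The next lemma is from \cite{BBGGPV}.
We write $\norm{\phi}_*=\norm{\phi}_{L^{\frac{n}{n-2},\infty}(\Omega)}+\norm{\nabla\phi}_{L^{\frac{n}{n-1},\infty}(\Omega)}$.

\begin{lemma}\label{Trunc}
If $\phi\in V(r_0)$ and $\int_{\set{\abs\phi<t}}\abs{\nabla\phi}^2\le at$ for all $t>0$, then $\norm{\phi}_*\le Ca$.
\end{lemma}
\begin{proof}
Applying \eqref{Sob} to the truncations of $\phi$ gives $\abs{\set{\abs\phi\ge t}}\le C(a/t)^{\frac n{n-2}}$.
Hence $\abs{\set{\abs{\nabla\phi}>s}}\le at/s^2+C(a/t)^{\frac n{n-2}}$, and we choose $t^{n-1}=as^{n-2}$.
\end{proof}

\subsection{The reduced operator}

Most of our work concerns the operator $L_0u=-\dv(\mathbf A\nabla u)+\vec c\cdot\nabla u$, whose form is
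\[
\cE(u,\phi)=\int_\Omega\mathbf A\nabla u\cdot\nabla\phi+(\vec c\cdot\nabla u)\phi.
\]
Without further qualification, a \emph{solution} in $\Omega(R)$ is a function $u\in W^{1,2}(\Omega(R))$ with $\cE(u,\phi)=0$ for all $\phi\in V(R)$.
For a \emph{supersolution} we require $\cE(u,\phi)\ge0$ when $\phi\ge0$, and for a \emph{subsolution} the reverse inequality.

Let $\varepsilon_0$ be a sufficiently small structural constant.
We fix $R_0\le r_0$ such that the $L^{n,1}$ norm of $\vec c$ on each ball of radius $R_0$ is at most $\varepsilon_0$; if $\vec c=0$ we can take $R_0=r_0$.
\emph{From now on, all balls in which an equation is considered have radius at most $R_0$.}
By \eqref{Sob},
\begin{equation}\label{coercive}
\cE(\phi,\phi)\ge\frac\lambda2\norm{\nabla\phi}_2^2,\qquad\phi\in V(R_0).
\end{equation}

\begin{lemma}\label{Basic}
\begin{enumerate}
\item If $w\ge0$ is a subsolution in $\Omega(2r)$, then $\sup_{\Omega(r)}w\le Cr^{-n}\int_{\Omega(2r)}w$. This applies to $w=\abs u$ when $u$ is a solution.
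\item If $v$ is a supersolution in $\Omega(R)$ and $\inf v>0$, then $\log^+(t/v)$ is a subsolution for every $t>0$, and for all bounded $\eta\in V(R)$,
\begin{equation}\label{log}
\int_\Omega\eta^2\abs{\nabla\log v}^2\le C\int_\Omega\abs{\nabla\eta}^2.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Moser's iteration \cite[\S8.6]{GT01}, which uses the domain only through \eqref{Sob}; the drift term is absorbed because $\varepsilon_0$ is small.
For (b), a convex, nonincreasing Lipschitz function of a supersolution is a subsolution.
To get \eqref{log}, test with $\eta^2/v$ and bound the drift term by $\norm{\vec c}_{L^n(\Omega(R))}\norm{\eta}_{2^*}\norm{\eta\nabla\log v}_2$.
\end{proof}

Connectedness of $\Omega$ plays no role in Sections~\ref{sec2}--\ref{sec4}, so our results apply to each of the open sets $\Omega_S=\bigcup_{i\in S}\Omega_i$, with its own Neumann problem.
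We denote the corresponding spaces and forms by $V_S(R)$ and $\cE_S$.
Let $I$ be the set of all indices.
A \emph{cut} is a nonempty proper subset $S$ of $I$, and we set
\[
E_S=\Omega_S\cap\Omega_{I\setminus S},\qquad E_I=\varnothing.
\]

\begin{lemma}\label{Comparison}
Let $S\subset I$ and let $D\subset\Omega_S(R)$ be measurable.
Suppose that $h\in W^{1,2}(\Omega_S(2R))$ satisfies $\cE_S(h,\phi)=0$ for all $\phi\in V_S(R)$ that vanish a.e. in $D$, and that $v\in W^{1,2}(\Omega(2R))$ is a supersolution in $\Omega(R)$.
If $h\le v$ a.e. in $D$, in $E_S(R)$ and in $\Omega_S(2R)\setminus B_R$, then $h\le v$ a.e. in $\Omega_S(R)$.
\end{lemma}
\begin{proof}
The function $\phi=(h-v)^+$ belongs to $V_S(R)$ and vanishes in $D\cup E_S$.
Since $\Omega_S$ and $\Omega_{I\setminus S}$ form an open cover of $\Omega$, its extension by zero belongs to $V(R)$.
Hence $\cE_S(\phi,\phi)=\cE_S(h,\phi)-\cE(v,\phi)\le0$, and $\phi=0$ by \eqref{coercive}.
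\end{proof}

The following lemma reduces the question of regularity for $L$ to the same question for $L_0$ with zero data.

\begin{lemma}\label{Reduction}
\begin{enumerate}
\item Let $u$ satisfy \eqref{weak} near $x_0$. Then $u$ is bounded near $x_0$, and for small $R$ there are solutions $u_R$ in $\Omega(R)$ with $\sup_{\Omega(R)}\abs{u-u_R}\to0$ as $R\to0$.
If $\cF=0$ and $R$ is small, then $\sup_{\Omega(R/2)}\abs u\le C_R\norm{u}_{L^{2^*}(\Omega(R))}$.
\item If $R$ is small and $u_0$ is a solution in $\Omega(R)$ with $\abs{u_0}\le1$, then there is $u$ satisfying \eqref{weak} with $\cF=0$ and $\abs{u-u_0}\le\omega(R)$, where $\omega(R)\to0$ as $R\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta(R)$ be the sum of the Lorentz norms of the data restricted to $B_R$, so that $\delta(R)\to0$.
On a Lipschitz piece, the $L^{\frac{n-1}{n-2},\infty}(\partial\Omega_i)$ norm of $\phi$ is at most a multiple of $\norm\phi_*$, by \cite[\S2.4]{KS23}.
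So $\abs{\cF(\phi)}\le C\delta(R)\norm\phi_*$ on $V(R)$, where $C$ also depends on the Lipschitz characters if boundary data are present.
Let $z\in V(R)$ satisfy $\cE(z,\cdot)=\cF$ on $V(R)$. We claim that
\begin{equation}\label{zbound}
\norm{z}_\infty\le C\delta(R).
\end{equation}
Given a bounded function $h$, let $\phi\in V(R)$ satisfy $\cE(\psi,\phi)=\int h\psi$ for all $\psi\in V(R)$.
If $\psi$ is the truncation of $\phi$ at $\pm t$, then $\cE(\psi,\psi)=\cE(\psi,\phi)\le t\norm h_1$.
Lemma~\ref{Trunc} gives $\norm\phi_*\le C\norm h_1$, and \eqref{zbound} follows since $\int hz=\cF(\phi)$.

For $w\in L^{2^*}(\Omega(R))$, define $\cT w\in V(R)$ by $\cE(\cT w,\phi)=-\int w(\vec b\cdot\nabla\phi+d\phi)$.
By \eqref{coercive} and \eqref{zbound}, the norms of $\cT$ on $L^{2^*}(\Omega(R))$ and on $L^\infty(\Omega(R))$ tend to $0$ with $R$, and we may assume that both are at most $\frac12$.
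Then $u=\sum_{k\ge0}\cT^ku_0$ proves (b).

For (a), the function $u_R=u-\cT u-z$ is a solution in $\Omega(R)$, and $u=\sum_{k\ge0}\cT^k(u_R+z)$.
If $\rho<\rho'\le R$, then $\cT(w\chi_{\Omega\setminus B_{\rho'}})$ is a solution in $\Omega(\rho')$, so Lemma~\ref{Basic}(a) gives
\[
\sup_{\Omega(\rho)}\abs{\cT w}\le\tfrac12\sup_{\Omega(\rho')}\abs w+C(\rho'-\rho)^{1-\frac n2}\norm w_{2^*}.
\]
Using this $k$ times, with equally spaced radii between $R/2$ and $3R/4$, we obtain
\[
\sup_{\Omega(R/2)}\abs{\cT^kw}\le2^{-k}\sup_{\Omega(3R/4)}\abs w+C_Rk^{n/2}2^{-k}\norm w_{2^*}.
\]
We take $w=u_R+z$, which is bounded in $\Omega(3R/4)$ by Lemma~\ref{Basic}(a) and \eqref{zbound}, and sum over $k$.
This shows that $u$ is bounded in $\Omega(R/2)$, with the stated estimate when $\cF=0$.
Once $u$ is bounded, $u-u_R=\cT u+z$ tends to $0$ uniformly as $R\to0$.
\end{proof}

\subsection{Geometric means}

We measure the size of a function $v\ge0$ on a piece by
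\[
m_i(v,r)=\exp\fint_{\Omega_i(r)}\log v.
\]
This is homogeneous and monotone in $v$, and it is at most the average of $v$.
Applying the last fact to $v/(v+w)$ and $w/(v+w)$ gives
\begin{equation}\label{superadd}
m_i(v+w,r)\ge m_i(v,r)+m_i(w,r).
\end{equation}
We fix $\Theta=4K$.

\begin{lemma}\label{Means}
Let $v\ge0$ be a supersolution in $\Omega(\Theta r)$, and suppose that $\Omega_i$ meets $B_{r/2}$.
\begin{enumerate}
\item For $r\le\rho\le2r$ we have $c\,m_i(v,r)\le m_i(v,\rho)\le C\,m_i(v,r)$.
\item We have $v\ge c\,m_i(v,r)$ on at least three quarters of $\Omega_i(r)$. Conversely, if $v\ge t$ on a subset of $\Omega_i(r)$ of measure at least $\gamma r^n$, then $m_i(v,r)\ge c_\gamma t$.
\item If all the pieces meet $B_{r/2}$, then $\inf_{\Omega(r)}v\ge c\min_{j\in I}m_j(v,r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $v$ by $v+\delta$ and letting $\delta\to0$, we may assume that $\inf v>0$.
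By \eqref{log} and \eqref{PI}, the mean square oscillation of $\log v$ on $\Omega_i(2r)$ is at most $C$.
Since $\abs{\Omega_i(r)}\ge r^n/K$, it follows that
\[
\int_{\Omega_i(2r)}\abs{\log v-\log m_i(v,r)}^2\le Cr^n.
\]
This gives (a), and (b) follows by Chebyshev's inequality.
For (c), apply Lemma~\ref{Basic}(a) to $\log^+(t/v)$ with $t=\min_jm_j(v,r)$.
\end{proof}

%------------------------------------------------------------------------------%
\section{Estimates for supersolutions}\label{sec3}
%------------------------------------------------------------------------------%

In this section the center $x_0$ is arbitrary.
We aim at the following estimate, in which the constant does not depend on the ratio $R/r$.

\begin{proposition}\label{Persistence}
Let $r\le R$, and suppose that all the pieces meet $B_{r/2}$.
If $v\ge0$ is a supersolution in $\Omega(\Theta R)$, then $m_i(v,r)\ge c\,m_i(v,R)$ for every $i\in I$.
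\end{proposition}

The proof is by induction on the number of pieces.
Two of the lemmas below contain the inductive hypothesis among their assumptions.

\subsection{Capacitary potentials}

Let $D\subset\Omega(\rho)$ be measurable and let $R\ge2\rho$.
The set $\mathcal K=\set{\phi\in V(R):\phi\ge1\text{ a.e. in }D}$ is closed and convex.
By Stampacchia's theorem \cite{Sta65} and \eqref{coercive}, there is a unique $e\in\mathcal K$ with $\cE(e,\phi-e)\ge0$ for all $\phi\in\mathcal K$.
We call $e$ the \emph{potential of $D$ in $\Omega$ with outer radius $R$}.
It is a supersolution in $\Omega(R)$, and
\begin{equation}\label{pot}
\cE(e,\phi)=0\quad\text{if $\phi\in V(R)$ vanishes a.e. in $D$}.
\end{equation}
The choices $\phi=e^+$ and $\phi=\min(e,1)$ in $\mathcal K$ show that $0\le e\le1$, so $e=1$ in $D$.

\begin{lemma}\label{OneScale}
In this situation, $\norm{\nabla e}_2^2+\norm e_*\le C\cp_0D$.
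If $\cp_0D>0$, then $e\ge c\rho^{2-n}\cp_0D$ on a subset of $\Omega(2\rho)$ of measure at least $c\rho^n$.
\end{lemma}
\begin{proof}
Let $\zeta$ be a standard cutoff that equals $1$ in $B_\rho$ and is supported in $B_{2\rho}$.
Put $X=\int\mathbf A\nabla e\cdot\nabla e$ and $Y=\int\abs{\vec c}\abs{\nabla e}$.
If $\phi$ is admissible for $\cp_0D$, then $\zeta\phi\in\mathcal K$, so $\norm{\nabla e}_2\le C\norm{\nabla(\zeta\phi)}_2\le C\norm{\nabla\phi}_2$.
Conversely, \eqref{ext} gives $\cp_0(D\cap\Omega_i)\le CX$ for each $i$.
Hence $X$ is comparable to $\cp_0D$.

For $0<t\le1$ we use $\min(e,t)-te$ in \eqref{pot}, and obtain
\[
\lambda\int_{\set{e<t}}\abs{\nabla e}^2\le t(X+Y).
\]
This is also true for $t>1$, so $\norm e_*\le C(X+Y)$ by Lemma~\ref{Trunc}.
Since $Y\le C\varepsilon_0\norm e_*$ and $\varepsilon_0$ is small, we have $Y\le X/2$ and $\norm e_*\le CX$.

Next, using $\zeta-e$ in \eqref{pot} gives $\int\mathbf A\nabla e\cdot\nabla\zeta\ge X-Y\ge X/2$.
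Therefore, with $H=\set{e\ge t}\cap\Omega(2\rho)$,
\[
c\rho X\le\int_{\Omega(2\rho)\setminus H}\abs{\nabla e}+\int_H\abs{\nabla e}\le C\rho^{n/2}(tX)^{1/2}+CX\abs H^{1/n}.
\]
If $t$ is a small multiple of $\rho^{2-n}X$, the first term on the right is absorbed, and $\abs H\ge c\rho^n$.
\end{proof}

We now add up the contributions of different scales.

\begin{lemma}\label{ManyScales}
Let $r\le R$, let $D\subset\Omega(R)$ be measurable, and let $e$ be its potential in $\Omega$ with outer radius at least $4\Theta R$.
\begin{enumerate}
\item We have $r^{-n}\int_{\Omega(r)}e\le C\,\cW(D,r)$.
\item If Proposition~\ref{Persistence} holds for $\Omega$ and all the pieces meet $B_{r/2}$, then
\[
\max_{j\in I}m_j(e,r)\ge c\min\bigl(1,\cW(D,r)\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho_k=2^kr$, for those $k\ge0$ with $\rho_k<2R$.
Put $D_0=D(r)$, $D_k=D(\rho_k)\setminus B_{\rho_{k-1}}$ for $k\ge1$, and $a_k=\rho_k^{2-n}\cp_0D_k$.
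By monotonicity and subadditivity, $\sum_ka_k$ is comparable to $\cW=\cW(D,r)$.
Let $e_k$ be the potential of $D_k$ with the same outer radius as $e$, and let $w=\sum_ke_k$.

Lemma~\ref{OneScale} gives $\int_{\Omega(\rho)}e_k\le C\rho^2\cp_0D_k$ for every $\rho$.
By \eqref{pot} and Lemma~\ref{Basic}(a), it follows that $e_k\le Ca_k$ in $\Omega(3\rho_k)\setminus B_{2\rho_k}$, and also in $\Omega(\rho_k/4)$ if $k\ge1$.
Using $(e_k-Ca_k)^+\chi_{\Omega\setminus B_{2\rho_k}}$ in \eqref{pot}, we see that the same bound holds in all of $\Omega\setminus B_{2\rho_k}$.

These estimates give $r^{-n}\int_{\Omega(r)}e_k\le Ca_k$ for all $k$.
Since $e\le w$ by Lemma~\ref{Comparison} with $S=I$, this proves (a).

They also show that, at almost every point, $e_k\le Ca_k$ for all but at most four values of $k$.
Hence $w\le4+C\cW$, and Lemma~\ref{Comparison} gives $w\le(4+C\cW)e$.
On the other hand, by Lemmas~\ref{OneScale} and \ref{Means}(b), for each $k$ there is $j$ with $m_j(e_k,2\rho_k)\ge ca_k$.
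Then $m_j(e_k,r)\ge ca_k$ by Proposition~\ref{Persistence}.
From \eqref{superadd} we get $\sum_jm_j(w,r)\ge c\cW$, which proves (b).
\end{proof}

\subsection{The main estimate}

The next lemma says that a lower bound on a group of pieces either survives or spreads to one more piece.

\begin{lemma}\label{Main}
Let $S$ be a cut and $T=I\setminus S$, and assume that Proposition~\ref{Persistence} holds for $\Omega_T$.
Let $r\le R$, and suppose that all the pieces meet $B_{r/2}$.
Let $v\ge0$ be a supersolution in $\Omega(\Theta^8R)$ with $m_i(v,R)\ge1$ for all $i\in S$.
Then at least one of the following holds.
\begin{enumerate}
\item $\int_r^R\rho^{1-n}\cp E_S(\rho)\,d\rho<1$, and $m_i(v,r)\ge c$ for all $i\in S$.
\item There are $\rho_*\in[r,R]$ and $j\in T$ such that $m_i(v,\rho_*)\ge c$ for all $i\in S\cup\set j$.
\end{enumerate}
\end{lemma}
\begin{proof}
The alternative that we select, as well as $\rho_*$ and $j$, will not depend on $v$, so we may assume that $\inf v>0$.
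Write $E=E_S=E_T$ and $\mu(s)=\min_{i\in S}m_i(v,s)$.
By Lemma~\ref{Means}(a), $\mu(s)\ge c$ for $R\le s\le\Theta^4R$.

We first construct a barrier.
For $r\le s\le\Theta^4R$, let $e_s$ be the potential of $E(\Theta s)$ in $\Omega$ with outer radius $\Theta^3s$.
We claim that there are structural constants $c_1,c_2>0$ such that
\begin{equation}\label{barrier}
v\ge c_1\mu(s)(c_2-e_s)\quad\text{in }\Omega_S(s).
\end{equation}
By Lemma~\ref{Means}(b), we can choose $c_1$ so that $D=\set{v\ge c_1\mu(s)}\cap\Omega_S(s)$ contains three quarters of $\Omega_i(s)$ for each $i\in S$.
Let $h$ be the potential of $D$ \emph{in $\Omega_S$} with outer radius $\Theta s$.
Parts (b) and (c) of Lemma~\ref{Means}, applied in $\Omega_S$, give $h\ge c_2$ in $\Omega_S(s)$.
The supersolution $v/(c_1\mu(s))+e_s$ is nonnegative, and it is at least $1$ in $D\cup E(\Theta s)$.
So it dominates $h$ by Lemma~\ref{Comparison}, and \eqref{barrier} follows.

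Next we choose $\rho_*$.
The function $w(\rho)=\cW(E(\Theta R),\rho)$ is continuous and nonincreasing.
By Lemma~\ref{ManyScales}(a), there is a structural $\varepsilon_1\in(0,1)$ with the following property: if $\rho\in[r,R]$ and $w(\rho)\le\varepsilon_1$, then $e_R\le c_2/2$ on half of each $\Omega_i(\rho)$.
For such $\rho$, \eqref{barrier} with $s=R$ and Lemma~\ref{Means}(b) give $\mu(\rho)\ge c$.
In particular, (a) holds if $w(r)\le\varepsilon_1$.

Otherwise, let $\rho_*$ be the largest $\rho\in[r,R]$ with $w(\rho)\ge\varepsilon_1$.
Either $\rho_*=R$, or $w\le\varepsilon_1$ on $[\rho_*,R]$.
In both cases,
\begin{equation}\label{stop}
\mu(s)\ge c\ \text{ for }\rho_*\le s\le\Theta^4R,\qquad \cW(E(\Theta^5R),\rho_*)\le C.
\end{equation}
For the second bound, note that the radii in $[\rho_*,R]$ contribute at most $\varepsilon_1$, and the larger ones at most $\cW(B_{\Theta^5R},R)=C$.

We now show that $v$ is bounded below on most of $E$, in the sense of capacity.
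Let $\rho_*\le\rho\le\Theta^3R$ and $s=2K\rho$.
By \eqref{stop}, Lemma~\ref{Means}(b) and \eqref{barrier}, there is a structural $t_0>0$ such that $v\ge t_0$ on half of $\Omega_i(\rho)$ for each $i\in S$, and $e_s\ge c_2/2$ in $\set{v<t_0}\cap\Omega_S(s)$.
We use the potential $e_s$ itself as the function $\eta$ in \eqref{log}.
Together with Lemma~\ref{OneScale}, this gives
\[
\int_{\Omega_S(s)}\abs{\nabla\log^+(t_0/v)}^2\le C\int_\Omega e_s^2\abs{\nabla\log v}^2\le C\cp E(\Theta^2\rho).
\]
For $0<t<t_0$, Lemma~\ref{CapLemma} applied to $\psi=\log^+(t_0/v)/\log(t_0/t)$ then yields
\[
\cp_0\bigl(\set{v<t}\cap\Omega_S(\rho)\bigr)\le\frac{C}{\log^2(t_0/t)}\cp E(\Theta^2\rho).
\]
Let $Z=\set{v<t}\cap E(\Theta^3R)$.
Integrating in $\rho$ and using \eqref{stop}, we obtain
\begin{equation}\label{bad}
\cW(Z,\rho_*)\le\frac{C\,\cW(E(\Theta^5R),\rho_*)}{\log^2(t_0/t)}\le\frac{C}{\log^2(t_0/t)}.
\end{equation}

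Finally, we pass to the other side of the cut.
Let $p$ be the potential of $E(\Theta R)$ \emph{in $\Omega_T$}, and let $q$ be the potential of $Z$ in $\Omega$, both with outer radius $\Theta^3R$.
The supersolution $v/t+q$ is at least $1$ in $E(\Theta^3R)$, so Lemma~\ref{Comparison} gives
\[
v\ge t(p-q)\quad\text{in }\Omega_T(\Theta^3R).
\]
Since $w(\rho_*)\ge\varepsilon_1$, Lemma~\ref{ManyScales}(b) in $\Omega_T$ provides $j\in T$ with $m_j(p,\rho_*)\ge c$.
Thus $p\ge c_3$ on three quarters of $\Omega_j(\rho_*)$, for a structural $c_3>0$.
By \eqref{bad} and Lemma~\ref{ManyScales}(a), we can fix a structural $t$ so small that $q\le c_3/2$ on three quarters of $\Omega_j(\rho_*)$.
Then $v\ge tc_3/2$ on half of $\Omega_j(\rho_*)$, and $m_j(v,\rho_*)\ge c$ by Lemma~\ref{Means}(b).
Together with \eqref{stop}, this is alternative (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Persistence}]
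Assume the result for unions of fewer pieces; for one piece there is nothing to assume.
If $r\ge\Theta^{-7}R$, the estimate follows from Lemma~\ref{Means}(a).
Otherwise the same lemma allows us to replace $R$ by $\Theta^{-7}R$.
So we may suppose that $v$ is a supersolution in $\Omega(\Theta^8R)$, and that $m_i(v,R)=1$.

We consider pairs $(S,\rho)$ with $i\in S\subset I$ and $\rho\in[r,R]$, such that $m_j(v,\rho)\ge c$ for all $j\in S$, and we start with $(\set i,R)$.
If $S=I$, then $v\ge c$ in $\Omega(\rho)$ by Lemma~\ref{Means}(c), and we are done.
If $S\neq I$, we apply Lemma~\ref{Main} to a multiple of $v$, with $\rho$ in place of $R$.
In case (a) we are done, and in case (b) we obtain a new pair with a larger set $S$.
The process stops after at most $N$ steps, so all the constants are structural.
\end{proof}

\subsection{The weak Harnack inequality}

A supersolution may be of order one on one piece and arbitrarily small on most of another.
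On a single piece, however, we have the following estimate.

\begin{theorem}\label{Harnack}
Let $\Omega$ be as in \eqref{union}, and suppose that $\Omega_i$ meets $B_{R/2}$, where $3\Theta R\le R_0$.
If $v\ge0$ is a supersolution in $\Omega(3\Theta R)$, then
\[
\exp\fint_{\Omega_i(R)}\log v\le C\inf_{\Omega_i(R)}v,
\]
where $C$ depends only on $n$, $\lambda$, $\Lambda$, $M$ and $N$.
\end{theorem}
\begin{proof}
Let $x\in\Omega_i(R)$ be a Lebesgue point of $v$, and let $m(\rho)$ be the geometric mean of $v$ on $\Omega_i\cap B_\rho(x)$.
Since $B_R\subset B_{2R}(x)$, Lemma~\ref{Means}(b) gives $m(2R)\ge c\,m_i(v,R)$.

Put $\delta_j=\dist(x,\Omega_j)$, and remove from $(0,2R]$ the intervals $[\delta_j/(2\Theta),2\delta_j]$.
At most $N$ intervals remain.
As $\rho$ ranges over one of them, each piece either always meets $B_{\rho/2}(x)$ or always misses $B_{2\Theta\rho}(x)$.
Proposition~\ref{Persistence}, applied to the union of the pieces of the first kind, gives $m(\rho)\ge c\,m(\rho')$ for $\rho\le\rho'$ in this interval.
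We cross the removed intervals by Lemma~\ref{Means}(a).
Hence $m(\rho)\ge c\,m(2R)$ for all $\rho\le2R$.
Since $m(\rho)$ is at most the average of $v$ on $\Omega_i\cap B_\rho(x)$, letting $\rho\to0$ gives $v(x)\ge c\,m(2R)$.
\end{proof}

%------------------------------------------------------------------------------%
\section{The Wiener criterion}\label{sec4}
%------------------------------------------------------------------------------%

We now fix $x_0\in\partial\Omega$.
After decreasing $R_0$, we may discard the pieces whose closures do not contain $x_0$, so that $x_0\in\overline{\Omega_i}$ for all $i\in I$.
By \eqref{PI}, no remaining piece is thin at $x_0$.

\begin{definition}
The Wiener graph at $x_0$ has vertex set $I$, and distinct vertices $i$ and $j$ are adjacent if $\Omega_i\cap\Omega_j$ is not thin at $x_0$.
\end{definition}

A finite union of thin sets is thin.
So the Wiener graph is connected if and only if $E_S$ is not thin for any cut $S$.

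\subsection{Oscillation estimates}

We call an interval $[\rho,\rho']$ \emph{mixing} if $\rho'\ge2\rho$ and
\[
\int_\rho^{\rho'}\frac{\cp E_S(t)}{t^{n-2}}\,\frac{dt}{t}\ge1\quad\text{for every cut }S.
\]
Let $\cN(r,R)$ be the largest number of mixing subintervals of $[r,R]$ with disjoint interiors.
If the Wiener graph is connected, then $\cN(r,R)\to\infty$ as $r\to0$.

\begin{theorem}\label{Oscillation}
Let $u$ be a bounded solution in $\Omega(R)$, where $R\le R_0$. Then, for $0<r<R$,
\[
\osc_{\Omega(r)}u\le C\exp\bigl(-c\,\cN(r,R)\bigr)\osc_{\Omega(R)}u,
\]
where $C$ and $c$ depend only on $n$, $\lambda$, $\Lambda$, $M$ and $N$.
\end{theorem}
\begin{proof}
Let $k$ be the least integer with $2^k\ge\Theta^8$.
By iteration, it suffices to show that the oscillation decreases by a factor $1-c$ when $\cN(r,R)\ge k+N$.
In this case $[r,R']$ contains $N$ mixing intervals with disjoint interiors, where $R'=\Theta^{-8}R$.

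We may assume that $\inf u=0$ and $\sup u=1$ in $\Omega(R)$.
Fix $i\in I$.
One of the functions $v=u$ and $v=1-u$ is at least $\frac12$ on half of $\Omega_i(R')$, and then $m_i(v,R')\ge c$.
We go through the mixing intervals in decreasing order, starting with $S=\set i$.
By Proposition~\ref{Persistence}, the lower bounds already obtained on the pieces of $S$ remain valid, up to a structural factor, at the upper endpoint of the next interval.
If $S\ne I$, we apply Lemma~\ref{Main} on that interval.
Alternative (a) is excluded, so we gain a new piece.
After at most $N-1$ intervals we have $S=I$, and Proposition~\ref{Persistence} gives $m_j(v,r)\ge c$ for all $j$.
Hence $v\ge c$ in $\Omega(r)$ by Lemma~\ref{Means}(c).
\end{proof}

In the opposite direction, a cut with a small Wiener integral almost decouples the problem.

\begin{lemma}\label{Decouple}
Let $S$ be a cut and $T=I\setminus S$.
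Let $e$ be the potential of $E_S(2R)$ in $\Omega$ with outer radius $8\Theta R$.
\begin{enumerate}
\item There is a solution $u$ in $\Omega(R)$ such that $0\le u\le1$, $u\ge1-e$ in $\Omega_S(R)$, and $u\le e$ in $\Omega_T(R)$.
\item If $u$ is a solution in $\Omega(2R)$ with $\abs u\le1$, then there is a solution $h$ in $\Omega_S(R)$, for the Neumann problem of $\Omega_S$, such that $\abs h\le1$ and $\abs{u-h}\le2e$ in $\Omega_S(R)$.
\end{enumerate}
Moreover,
\begin{equation}\label{esmall}
r^{-n}\int_{\Omega(r)}e\le C\,\cW(E_S(2R),r),\qquad 0<r\le R.
\end{equation}
\end{lemma}
\begin{proof}
Since $e=1$ in $E_S(2R)$, the function $\psi=(1-e)\chi_{\Omega_S}$ belongs to $W^{1,2}(\Omega(2R))$ and vanishes in $\Omega_T(2R)$.
Let $u\in\psi+V(R)$ be the solution in $\Omega(R)$ given by the Lax-Milgram theorem.
By Lemma~\ref{Comparison}, $0\le u\le1$.
The same lemma gives $1\le u+e$ in $\Omega_S(R)$ and $0\le e-u$ in $\Omega_T(R)$, which is (a).

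For (b), let $h\in u+V_S(R)$ satisfy $\cE_S(h,\cdot)=0$ on $V_S(R)$.
Then $\abs h\le1$, and Lemma~\ref{Comparison} gives $\pm h\le\pm u+2e$.
Finally, \eqref{esmall} is Lemma~\ref{ManyScales}(a).
\end{proof}

\begin{corollary}\label{Holder}
The following are equivalent.
\begin{enumerate}
\item There are $C_1,\alpha>0$ such that $\osc_{\Omega(r)}u\le C_1(r/R)^\alpha\osc_{\Omega(R)}u$ for all small $R$, all $r<R$, and all bounded solutions $u$ in $\Omega(R)$.
\item There is $\gamma>0$ such that $\cp E_S(r)\ge\gamma r^{n-2}$ for all cuts $S$ and all small $r$.
\end{enumerate}
\end{corollary}
\begin{proof}
If (b) holds, then $\cN(r,R)\ge c_\gamma\log(R/r)-1$, and Theorem~\ref{Oscillation} gives (a).
If (a) holds, fix $\theta\in(0,1)$ with $C_1\theta^\alpha\le\frac12$.
Comparing the averages on $\Omega_S(\theta R)$ and $\Omega_T(\theta R)$ of the solution in Lemma~\ref{Decouple}(a), we get
\[
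\tfrac12\ge\osc_{\Omega(\theta R)}u\ge1-C\,\cW(E_S(2R),\theta R)\ge1-C(\theta R)^{2-n}\cp E_S(2R).\qedhere
\]
\end{proof}

\subsection{Regular and irregular points}

We first describe the behavior of solutions at an arbitrary boundary point.

\begin{theorem}\label{Limits}
Let $\Omega$ be as in \eqref{union}, and let the coefficients of $L$ satisfy \eqref{coeff}.
Let $S_1,\dots,S_k$ be the components of the Wiener graph at $x_0\in\partial\Omega$.
If $u$ satisfies \eqref{weak} near $x_0$, then there are numbers $\ell_1,\dots,\ell_k$ such that
\begin{equation}\label{meanlimit}
\lim_{r\to0}\fint_{\Omega_{S_j}(r)}\abs{u-\ell_j}=0,\qquad j=1,\dots,k.
\end{equation}
Every vector $(\ell_1,\dots,\ell_k)\in\bR^k$ occurs in this way for some $u$ with zero data.
\end{theorem}
\begin{proof}
If $k=1$, the existence of the limit follows from Theorem~\ref{Oscillation} and Lemma~\ref{Reduction}(a), and Lemma~\ref{Reduction}(b) with $u_0=1$ gives a nonzero limit.

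Let $k\ge2$ and $S=S_j$.
Then $E_S$ is thin, so $\delta_R=\cW(E_S(2R),0)$ tends to $0$ with $R$, by dominated convergence.
Suppose first that $u$ is a solution for $L_0$ with $\abs u\le1$.
The Wiener graph of $\Omega_S$ is connected, so the function $h$ in Lemma~\ref{Decouple}(b) has a limit $\ell_R$ at $x_0$, by Theorem~\ref{Oscillation} in $\Omega_S$.
By \eqref{esmall},
\[
\limsup_{r\to0}\fint_{\Omega_S(r)}\abs{u-\ell_R}\le C\delta_R.
\]
Hence $\abs{\ell_R-\ell_{R'}}\le C(\delta_R+\delta_{R'})$, and \eqref{meanlimit} holds with $\ell_j=\lim_{R\to0}\ell_R$.
The case of general $u$ follows by uniform approximation, using Lemma~\ref{Reduction}(a).

For the last assertion, apply Lemma~\ref{Decouple}(a) to each $S_j$, and then Lemma~\ref{Reduction}(b).
We obtain $k$ functions satisfying \eqref{weak} in $\Omega(R)$ with zero data, whose vectors of limits tend to the standard basis of $\bR^k$ as $R\to0$.
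For small $R$ these vectors span $\bR^k$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{Wiener}
Let $\Omega\subset\bR^n$, $n\ge3$, be a bounded domain with the interior cone condition or, more generally, a finite union of bounded uniform domains.
Let the coefficients of $L$ satisfy \eqref{coeff}, and let $x_0\in\partial\Omega$.
The following are equivalent.
\begin{enumerate}
\item The point $x_0$ is regular for the Neumann problem for $L$.
\item The point $x_0$ is regular for the Neumann problem for the Laplacian.
\item The Wiener graph at $x_0$ is connected.
\item There are no $R>0$ and relatively closed set $E\subset\Omega(R)$, thin at $x_0$, such that $\Omega(R)\setminus E$ is the union of two disjoint open sets neither of which is thin at $x_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem~\ref{Oscillation} and Lemma~\ref{Reduction}(a) show that (c) implies (a), and Theorem~\ref{Limits} shows that (a) implies (c).
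Since this applies to the Laplacian, (b) is equivalent to (c) as well.

Suppose that (c) fails, so that $E_S$ is thin for some cut $S$.
Let $\psi$ and $1-\psi$ form a continuous partition of unity on $\Omega(R_0)$, subordinate to $\Omega_S$ and $\Omega_{I\setminus S}$.
The set $E=\set{\psi=\frac12}$ is relatively closed and is contained in $E_S$, so it is thin.
The open sets $\set{\psi>\frac12}$ and $\set{\psi<\frac12}$ contain $\Omega_S(R_0)\setminus E_S$ and $\Omega_{I\setminus S}(R_0)\setminus E_S$, respectively, so they are not thin.
Thus (d) fails.

Conversely, suppose that (d) fails, and write $\Omega(R)\setminus E=U_1\cup U_2$.
We claim that for each $i\in I$ one of the sets $U_1\cap\Omega_i$ and $U_2\cap\Omega_i$ is thin.
For small $r$, choose $l=l(r)\in\set{1,2}$ so that $U_l$ occupies at most half of $\Omega_i(r)$.
Let $\eta$, with $0\le\eta\le1$, be admissible for the capacity of an open neighborhood of $E(2Kr)$.
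Then $\psi=2(1-\eta)\chi_{U_l}$ belongs to $W^{1,2}(\Omega_i(2Kr))$, and $U_l\subset\set{\psi\ge1}\cup\set{2\eta\ge1}$.
Applying Lemma~\ref{CapLemma} and taking the infimum over $\eta$ and the neighborhood, we obtain
\begin{equation}\label{minor}
\cp\bigl(U_l\cap\Omega_i(r)\bigr)\le C\cp E(2Kr).
\end{equation}
The right side is $o(r^{n-2})$, so both $U_l\cap\Omega_i(r)$ and $E(r)$ have measure $o(r^n)$.
The proportion of $\Omega_i(r)$ occupied by $U_1$ is therefore close to $0$ or to $1$, and it is continuous in $r$.
So $l(r)$ is constant for small $r$, and the claim follows by integrating \eqref{minor}.

Let $S$ be the set of $i$ for which $U_2\cap\Omega_i$ is thin.
Since neither $U_1$ nor $U_2$ is thin, $S$ is a cut.
For $i\in S$ and $j\notin S$, the set $\Omega_i\cap\Omega_j\cap B_R$ is contained in $E\cup(U_2\cap\Omega_i)\cup(U_1\cap\Omega_j)$, which is thin.
Thus (c) fails.
\end{proof}

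Regularity can also be tested on global solutions with smooth data.

\begin{corollary}
In the setting of Theorem~\ref{Wiener}, suppose that the form in \eqref{weak} defines an isomorphism $L\colon W^{1,2}(\Omega)\to W^{1,2}(\Omega)^*$, as it does for $-\Delta+1$.
Then $x_0$ is regular if and only if $L^{-1}f$ has a limit at $x_0$ for every $f\in C_c^\infty(\Omega)$.
\end{corollary}
\begin{proof}
Only one direction needs proof.
If $x_0$ is irregular, Theorem~\ref{Limits} and multiplication by a cutoff give $u\in W^{1,2}(\Omega)$ that has no limit at $x_0$, and such that the functional $Lu$ vanishes on some $V(R)$.
The space $V(R)$ is the annihilator of $C_c^\infty(\Omega\setminus\overline{B_R})$.
So $Lu$ is the limit in $W^{1,2}(\Omega)^*$ of functions $f_k$ from the latter space.
Then $L^{-1}f_k\to u$ in $W^{1,2}(\Omega)$, and uniformly near $x_0$ by Lemma~\ref{Reduction}(a).
Hence some $L^{-1}f_k$ has no limit at $x_0$.
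\end{proof}

\begin{example}
Divide the unit ball into three congruent wedges by three walls that meet along $\set{x_1=x_2=0}$.
In the $l$-th wall, open an arbitrary nonempty, relatively open set of holes $H_l\subset B_{1/2}(0)$, disjoint from the common edge.
The resulting domain has the cone condition, and the origin is regular if and only if at least two of the sets $H_l$ are not thin there.
Indeed, if two of them are thin, their union cuts off a wedge, and (d) fails.
For the converse, write each wedge near the origin as the region above a Lipschitz graph, and lower the graph by a small multiple of its distance to $\partial\Omega$.
This gives three Lipschitz pieces whose pairwise overlaps contain the sets $H_l$, so (c) applies.
If $H_l$ consists of discs of radii $\varepsilon_k2^{-k}$, $\varepsilon_k\le\frac18$, centered at distance $2^{-k}$ from the origin, then it is thin exactly when $\sum_k\varepsilon_k^{n-2}<\infty$.
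The holes in different walls may occur at unrelated scales.
\end{example}

%------------------------------------------------------------------------------%
\section{Neumann Green's function}
%------------------------------------------------------------------------------%

In this section $L=-\dv(\mathbf A\nabla\cdot)+1$, so that $\vec c=0$, and we consider all the pieces again.
We recall the usual construction of the Green function (see \cite[\S5]{KS23}).
Let $G_\varepsilon(\cdot,y)\ge0$ solve the Neumann problem in $\Omega$ with $f=\abs{B_\varepsilon(y)}^{-1}\chi_{B_\varepsilon(y)}$.
Testing with truncations gives $\norm{\min(G_\varepsilon(\cdot,y),t)}_{W^{1,2}}^2\le Ct$.
By the Sobolev inequality on the pieces, $G_\varepsilon(\cdot,y)$ is bounded in $L^{\frac n{n-2},\infty}(\Omega)$.
Lemma~\ref{Basic}(a) then shows that the limit $G$ satisfies $G(x,y)\le C\abs{x-y}^{2-n}$ for $\abs{x-y}\le r_0$, with $C$ depending also on $r_0$.
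Moreover, $G(x,\cdot)$ is the Green function of the adjoint operator.
Theorem~\ref{Harnack} provides the matching lower bound.

\begin{theorem}\label{Green}
Let $\Omega$ be as in \eqref{union}.
There are $C,r_1>0$, depending only on $n$, $\lambda$, $\Lambda$, $M$, $N$ and $r_0$, such that
\[
C^{-1}\abs{x-y}^{2-n}\le G(x,y)\le C\abs{x-y}^{2-n}
\]
whenever $x$ and $y$ belong to the same piece and $0<\abs{x-y}\le r_1$.
\end{theorem}
\begin{proof}
Let $x,y\in\Omega_i$, take $x$ as the center, and put $r=2\abs{x-y}$.
Since $\Omega_i$ is uniform, there is a ball $B$ of radius $cr$ whose double is contained in $\Omega_i(r)$.
By comparison with the Dirichlet Green function of the doubled ball, and the classical interior lower bound for the latter \cite{Sta65,GW82}, we have $G\ge t:=cr^{2-n}$ on $B\times B$.

Fix $y'\in B$ and let $v=\min(G(\cdot,y'),t)$.
This is a supersolution for $L$, so $\cE(v,\phi)\ge-t\int\phi$ for $\phi\ge0$.
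Let $z\in V(3\Theta r)$ satisfy $\cE(z,\phi)=\int\phi$ on $V(3\Theta r)$; then $0\le z\le Cr^2$ by \eqref{zbound}.
The function $v+tz$ is a supersolution in $\Omega(3\Theta r)$, and it is at least $t$ in $B$.
By Lemma~\ref{Means}(b) and Theorem~\ref{Harnack}, $v+tz\ge ct$ in $\Omega_i(r)$.
If $r_1$ is small, we conclude that $G(x,y')\ge ct/2$ for all $y'\in B$.
The same argument for $G(x,\cdot)$ and the adjoint operator gives the lower bound for $G(x,y)$.
\end{proof}

%------------------------------------------------------------------------------%
\section{Appendix}
%------------------------------------------------------------------------------%
\subsection{On the assumption \eqref{union}}

A bounded domain is a John domain if every point $x$ can be joined to a fixed point by a curve along which the distance to the boundary is at least a fixed multiple of the length traveled from $x$.
The Sobolev inequality holds in such domains \cite{Boj88}, so Lemmas~\ref{Basic} and \ref{Reduction} remain valid for data $f$ and $\vec F$.
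Nevertheless, the equivalence of (a) and (b) in Theorem~\ref{Wiener} is lost.

\begin{theorem}\label{John}
For every $n\ge3$ there are a John domain $\Omega\subset\bR^n$ with $0\in\partial\Omega$, and a function $a$ taking two positive values, such that $0$ is regular for the Neumann problem for $-\dv(a\nabla\cdot)$ and irregular for the Laplacian.
\end{theorem}
\begin{proof}
We first describe the domain.
Let $\Gamma_0,\dots,\Gamma_3$ be the open cones over four spherical caps with disjoint closures.
For $l=1,2,3$, choose a smooth spherical domain that contains the closed caps of $\Gamma_0$ and $\Gamma_l$, and whose closure misses the other two closed caps.
The \emph{bridge} $H_l(\rho)$ is the part of the cone over this domain where $\rho<\abs x<2\rho$.
Given pairs $(i_k,j_k)$ of distinct elements of $\set{1,2,3}$ and numbers $Q_k\ge10$, put $r_1=\frac12$, $r_{k+1}=r_k/Q_k^3$, and
\begin{gather*}
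D_k=H_{i_k}(r_k/Q_k^2)\cup\set{x\in\Gamma_0:r_k/Q_k^2<\abs x<2r_k/Q_k}\cup H_{j_k}(r_k/Q_k),\\
\Omega=\set{1<\abs x<2}\cup\bigcup_{l=1}^3\Gamma_l(2)\cup\bigcup_{k\ge1}D_k.
\end{gather*}
This is a John domain: from a point of $D_k$ one moves outward along $\Gamma_0$, crosses the outer bridge, and continues along $\Gamma_{j_k}$.
For $0<\sigma\le1$, let $a=\sigma$ in $\bigcup_kD_k\setminus(\Gamma_1\cup\Gamma_2\cup\Gamma_3)$ and $a=1$ elsewhere.
The Laplacian corresponds to $\sigma=1$.

Suppose that $u$ is harmonic in a stretch $\set{x\in\Gamma_l:s<\abs x<t}$, where $0\le4s\le t\le\infty$, with zero Neumann data on $\partial\Gamma_l$ and $\abs u\le1$.
By separation of variables, its mean on the cap $\abs x=\rho$ has the form $\alpha+\beta\rho^{2-n}$ with $\abs\beta\le Cs^{n-2}$, and for some fixed $\gamma>0$,
\begin{equation}\label{cone}
\abs{u(x)-\alpha}\le C\bigl((s/\abs x)^\gamma+(\abs x/t)^\gamma\bigr).
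\end{equation}

Near the inner and the outer bridge of $D_k$, the domain is modeled on
\[
U_i=\Gamma_i\cup H_i(1)\cup(\Gamma_0\setminus\overline{B_1}),\qquad U_j'=\Gamma_j\cup H_j(1)\cup\Gamma_0(2),
\]
with $a=1$ in $\Gamma_i$ or $\Gamma_j$, respectively, and $a=\sigma$ elsewhere.
By \eqref{cone}, a bounded solution in a model domain has a limit along each conical end, at $0$ or at $\infty$.
Since the origin has zero capacity, the maximum principle shows that the solution is determined by its limits at $\infty$.
In particular, bounded solutions in $U'_j$ are constant.

In $U_i$, fix a Lipschitz function $\psi$ that equals $0$ in $\Gamma_i$ and $1$ in $\Gamma_0\setminus\overline{B_1}$.
Let $w$ minimize $\int a\abs{\nabla w}^2$ subject to $w-\psi\in L^{2^*}(U_i)$.
Then $w$ is a solution with $0<w<1$, and its limits at $\infty$ are $0$ along $\Gamma_i$ and $1$ along $\Gamma_0$.
Its limit $\theta_i=\theta_i(\sigma)$ at the origin is its average on $\Gamma_i(1)$, so $0<\theta_i<1$.
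Comparison with $\psi$ gives $\int_{\Gamma_i}\abs{\nabla w}^2\le C\sigma$, and the Sobolev inequality in $\Gamma_i$ gives $\theta_i(\sigma)\le C\sqrt\sigma$.
We fix $\sigma_0$ with $\theta_2(\sigma_0)<\theta_2(1)$, and from now on $\sigma\in\set{\sigma_0,1}$.

The sphere $\abs x=r_k$ meets $\Omega$ in three caps.
Given a solution $u$ in $\Omega(r_k)$ with $\abs u\le1$, let $y_k=(y_k^1,y_k^2,y_k^3)$ be its means on these caps.
Let $P_{ij}$ be the linear map of $\bR^3$ that replaces $y^i$ by $(1-\theta_i)y^i+\theta_iy^j$ and leaves the other coordinates unchanged.
We claim that, if $Q_k$ and $Q_{k+1}$ exceed a number depending only on $k$, then
\begin{equation}\label{transfer}
\abs{y_{k+1}-P_{i_kj_k}y_k}\le2^{-k},\qquad\abs{u-y_{k+1}^l}\le2^{-k}\ \text{ on }\Gamma_l\cap\partial B_{r_{k+1}},\quad l=1,2,3.
\end{equation}
The second estimate follows from \eqref{cone}.
For the first, consider any sequence of such configurations, with a fixed pair $(i,j)$ and a fixed $\sigma$, along which $Q_k,Q_{k+1}\to\infty$.
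After passing to a subsequence, the constants $\alpha$ of the stretches between the bridges converge.
By Caccioppoli's inequality, we may also assume that the solutions, rescaled at the two bridges, converge to bounded solutions in $U_j'$ and $U_i$.
By \eqref{cone}, the limits of these solutions along their ends are the limits of the corresponding constants $\alpha$, and so are the limits of the coordinates of $y_k$ and $y_{k+1}$.
Write $y=\lim y_k$.
The solution in $U_j'$ is constant, so the value $y^j$ is passed on both to the inner stretch of $\Gamma_j$ and to the stretch of $\Gamma_0$.
The solution in $U_i$ is then $y^i+(y^j-y^i)w$, and the third cone contains no bridge of $D_k$.
Hence $\lim y_{k+1}=P_{ij}y$, which proves the claim.
We choose $Q_k$ increasing so fast that \eqref{transfer} holds for all $k$, all pairs, and both values of $\sigma$.

It remains to choose the pairs.
We list them in consecutive rounds.
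The $m$-th round consists of
\[
(2,3)\text{ once},\quad(2,1)\text{ repeated $p_m$ times},\quad(1,2)\text{ once},\quad(2,1)\text{ repeated $m$ times},
\]
where $p_m$ is the integer part of $\log m/\abs{\log(1-\theta_2(\sigma_0))}$.
Let $\xi_m$ be the value of $y^1-y^3$ at the beginning of the $m$-th round.
None of our maps changes $y^3$, and none increases the maximum norm.
If $y^1=y^2$ at the beginning of the round, then the first $1+p_m$ maps make $y^1-y^2$ equal to $\theta_2(1-\theta_2)^{p_m}\xi_m$, and the next one subtracts $\theta_1$ times this from $y^1$.
The last $m$ maps multiply $y^1-y^2$ by $(1-\theta_2)^m$.
Taking the errors in \eqref{transfer} into account, we obtain
\begin{equation}\label{recursion}
\xi_{m+1}=(1-\tau_m)\xi_m+O\bigl((1-\theta_2)^m+2^{-m}\bigr),\qquad\tau_m=\theta_1\theta_2(1-\theta_2)^{p_m}.
\end{equation}
This holds for every round that follows a complete round, or that begins with $y^1=y^2$.

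Let $\sigma=\sigma_0$, and let $u$ be any solution near $0$, normalized so that $\abs u\le1$.
Then $\tau_m\ge\theta_1\theta_2/m$, so $\sum\tau_m=\infty$, and \eqref{recursion} gives $\xi_m\to0$.
Also $y_k^3$ converges, and $y^1-y^2\to0$ along the beginnings of the rounds.
Since the maps $P_{ij}$ are averaging, all three coordinates of $y_k$ tend to the same limit.
By \eqref{transfer} and the maximum principle between consecutive spheres, $u$ has a limit at $0$.
So $0$ is regular, by Lemma~\ref{Reduction}(a).

For $\sigma=1$ we have $\tau_m\le Cm^{-\kappa}$ for some $\kappa>1$, because $\theta_2(1)>\theta_2(\sigma_0)$.
Let the $m_0$-th round begin at $r_k$, and let $u$ be the solution in $\Omega(r_k)$ with Dirichlet values $1$, $1$, $0$ on the three caps.
Then $0\le u\le1$ and $\xi_{m_0}=1$.
If $m_0$ is large, \eqref{recursion} gives $\xi_m\ge\frac12$ for all $m\ge m_0$.
Thus $u$ has no limit at $0$.
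\end{proof}

%------------------------------------------------------------------------------%
\end{document}
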